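\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\oP}{\overline{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ip}[2]{\langle\nabla #1,\nabla #2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\title{Complete Extremal K\"ahler Metrics on Open Toric Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Abreu's equation on every uniformly stable convex polygon, allowing the boundary measure to vanish on an arbitrary set of edges. The solution is then shown to define a complete metric, so the complement of any invariant divisor in a toric surface carries a complete extremal K\"ahler metric of finite volume in each uniformly stable class. This proves a conjecture of Donaldson in dimension two under uniform stability. No model is prescribed at infinity, and we see that these metrics survive perturbations of the class and exist where Poincar\'e-type metrics are obstructed.
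\end{abstract}
\maketitle

\section{Introduction}

On a compact manifold, the existence of Calabi's extremal K\"ahler metrics \cite{Cal} is governed by uniform stability. See \cite{D09,CLS2} for toric surfaces and \cite{CC,Tru} for the general theory. When stability fails, noncompact geometry is expected to take over. Donaldson conjectured \cite[Conjecture 7.2.3]{D02} that the moment polytope of an unstable toric manifold breaks into semistable pieces, whose new facets are given zero measure, and that each stable piece carries a \emph{complete} extremal metric on the complement of the divisor belonging to these facets. We are concerned with the second assertion.

Most work on complete extremal metrics on a divisor complement $X\setminus D$ begins by fixing the behavior near $D$. The standard choice is Poincar\'e type, abbreviated PT. Auvray \cite{Auv} showed that an extremal PT metric induces extremal metrics on the components of $D$, and the resulting constraints can be destroyed by a small change of K\"ahler class. Addison \cite{Add} introduced gnarled metrics to restore the openness of LeBrun--Simanca \cite{LBS} on a product model, and proposed extending them to compact $X$ and normal crossing $D$. In toric coordinates with $D=\{x=0\}$, both models have symplectic potentials $-\alpha(y)\log x+\beta(y)$, with $\alpha$ constant for PT metrics and affine for gnarled ones. Donaldson's conjecture predicts a complete metric whether or not such a model exists. To our knowledge, the surfaces for which it has been verified are those given by triangles and quadrilaterals, where the metrics are explicit \cite{ACG,Dix,AAS}, together with examples obtained by gluing \cite{Sek,Feng}.

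Let $P\subset\R^2$ be a bounded open convex polygon containing $0$. Let $\sigma$ be a measure on $\partial P$ which is a nonnegative multiple of length on each edge. An edge is \emph{null} or \emph{weighted} according as this multiple is zero or positive, and $F$ is the union of the closed null edges. A vertex is \emph{mixed} if it joins a null edge to a weighted one, and is a \emph{crossing} if it joins two null edges. There is a unique affine function $A$ for which
$$L(f)=\int_{\partial P}f\,d\sigma-\int_PAf$$
vanishes on affine functions. A convex function is \emph{normalized} if $f\geq f(0)=0$. We call $(P,\sigma)$ \emph{uniformly stable} if there is a $\delta>0$ with $L(f)\geq\delta\int_Pf$ for all normalized convex $f\in C^0(\oP)$.

A weighted edge $e$ has an affine defining function $\ell_e$, positive on $P$, with $|d\ell_e\wedge d\sigma|$ equal to the area form. A \emph{potential} is a function $u$ on $\oP\setminus F$ satisfying Guillemin's conditions \cite{Gui}. This means that $u-\sum\ell_e\log\ell_e$ is smooth on $\oP\setminus F$, and that the Hessian of $u$ is positive definite on $P$ and along each open weighted edge. It is \emph{integrable} if it lies in $L^1(P)\cap L^1(\sigma)$. With $H=(H^{ij})=(D^2u)^{-1}$, the K\"ahler metric $u_{ij}dx^idx^j+H^{ij}d\theta_id\theta_j$ has scalar curvature $2A$, and so is extremal, when $u$ solves Abreu's equation \cite{Abr}
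\begin{equation}\label{abreu}
\partial_i\partial_jH^{ij}=-A.
\end{equation}

\begin{thm}\label{thm:main}
Let $(P,\sigma)$ be uniformly stable. Up to affine functions, there is exactly one integrable potential which solves \eqref{abreu} and tends to $+\infty$ along $F$. Its Hessian metric $u_{ij}dx^idx^j$ is complete on $\oP\setminus F$.

In particular, let $P$ be the moment polygon of a K\"ahler class on a smooth toric surface $X$, let $D$ be any reduced invariant divisor, and let $\sigma$ be the lattice measure on the edges not belonging to $D$. If $(P,\sigma)$ is uniformly stable, then $X\setminus D$ carries a complete invariant extremal K\"ahler metric of finite volume with moment polygon $P$.
\end{thm}

No rationality is required of $P$, so the theorem also applies to the irrational pieces that can occur in Donaldson's decomposition. Uniform stability is stronger than the strict positivity of $L$ in the original conjecture. Proposition \ref{prop:criterion} shows that the two differ only when an explicit inequality along $F$ degenerates to an equality. We do not treat that borderline case.

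\begin{cor}\label{cor:main}
\textup{(a)} For a toric surface $X$ and an invariant divisor $D$, the uniformly stable K\"ahler classes form an open set, which includes every class containing an invariant extremal PT metric. All classes near such a class therefore carry complete extremal metrics on $X\setminus D$.

\textup{(b)} For every $k\geq3$ there is a toric pair $(X,D)$, with $X\setminus D=\C^2$ and $D$ a chain of $k$ rational curves, which carries a complete extremal metric of finite volume but no extremal PT metric.
\end{cor}

Section 2 constructs the solution as a limit of cone metrics. Section 3 proves that it grows logarithmically, by comparing its graph with a projective image of itself. Section 4 proves completeness, where the main difficulty lies at the mixed vertices, and Section 5 studies the stability condition.

\section{Construction of the Metric}\label{sec:construction}

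We write $c,C$ for positive constants, and $a\approx b$ for $ca\leq b\leq Ca$. Let $u$ solve \eqref{abreu}, where for now $A$ is any smooth function on $\oP$. In affine coordinates $p=(x,y)$, set
$$w=\det H,\qquad(\xi,\eta)=Du,\qquad\phi=x\xi+y\eta-u.$$
The Laplacian of the K\"ahler metric on invariant functions is
$$\Delta f=\partial_i(H^{ij}f_j)=H^{ij}f_{ij}+\ip{\log w}{f}.$$
In the variables $(\xi,\eta)$ it is the trace of $D^2f$ with respect to $D^2\phi=H$. We have
\begin{equation}\label{ids}
\begin{gathered}
\Delta\log w=-A,\qquad H^{ij}w_{ij}=-Aw,\qquad\Delta\xi=\Delta\eta=0,\qquad\Delta\phi=2,\\
\ip{\xi}{f}=f_x,\qquad\ip{\eta}{f}=f_y,\qquad\ip{\phi}{f}=xf_x+yf_y.
\end{gathered}
\end{equation}
The coordinates $(\xi,y)$ are orthogonal. In them, with $V=\partial_\xi x=1/u_{xx}$, the equation takes the Toda form familiar from LeBrun's ansatz \cite{LeB}:
\begin{equation}\label{toda}
(\log w)_{\xi\xi}+w_{yy}=-AV.
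\end{equation}
The symmetric equation holds in the coordinates $(x,\eta)$. Integration by parts \cite{D02} gives
\begin{equation}\label{parts}
\int_PH^{ij}f_{ij}=L(f)
\end{equation}
whenever $f$ is a smooth function of $(p,u(p))$ with compact support in $\oP\setminus F$. In particular $L(u)=2|P|$ if $F$ is empty.

For $q\in P$, let $T_q$ be the affine function tangent to $u$ at $q$, and put
$$S_N(q)=\{u-T_q<N\},\qquad h(q)=\inf_{\partial P\setminus F}(u-T_q).$$
We use $h$ only when $F$ is empty or $u\to\infty$ along $F$, so that $S_N(q)\Subset P$ for $N<h(q)$. The following interior estimate of Chen--Li--Sheng will be used repeatedly.

\begin{thm}[{\cite[Theorem 3.6, Remark 3.7]{CLS1}}]\label{thm:CLS}
Let $0<N\leq\min(1,h(q))$. Let $\Psi$ be an affine map with $\Psi(q)=0$ which places $S_N(q)$ between two concentric disks of radii $1$ and $2$. Then $\Psi(S_N(q))\supset B_{2c}(0)$, and $\tilde u=N^{-1}(u-T_q)\circ\Psi^{-1}$ satisfies
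$$cI\leq D^2\tilde u\leq CI,\qquad|D^3\tilde u|\leq C\qquad\text{on }B_c(0).$$
The constants depend only on $\sup|A|$.
\end{thm}

Thus $S=S_N(q)$ is \emph{balanced}, meaning $S-q\subset C(q-S)$, and $\sqrt{w(q)}\approx|S|/N$. Moreover, the ball of radius $c\sqrt N$ about $q$ in the Hessian metric lies in $\Psi^{-1}(B_c(0))$, after decreasing the first constant $c$.

Now let $(P,\sigma)$ be uniformly stable, with $A$ affine. Choose a measure $\sigma_1$ for which every edge is weighted and any potential $u_1$ for it, and define $A_1$ by \eqref{abreu}. Put
$$(\sigma_t,A_t)=(1-t)(\sigma,A)+t(\sigma_1,A_1).$$
The corresponding functional satisfies $L_t\geq(1-t)L$ on convex functions, by \eqref{parts} for $u_1$. By Donaldson \cite[Proposition 2]{D08}, the set of $t>0$ for which $(\sigma_t,A_t)$ admits a solution is open.

\begin{prop}\label{prop:exist}
There are normalized solutions $u_t$ for all $t\in(0,1]$. Along a sequence $t\to0$ they converge to an integrable potential for $(P,\sigma)$ solving \eqref{abreu}. The convergence is smooth on compact subsets of $\oP\setminus F$ once the terms $\ell_e\log\ell_e$ of the weighted edges are subtracted.
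\end{prop}

Let $(t_0,1]$ be the maximal interval on which solutions exist, and consider $u=u_t$ along a sequence $t\downarrow t_0$. Set $F_0=F$ if $t_0=0$, and $F_0=\emptyset$ otherwise. It suffices to prove convergence on $\oP\setminus F_0$, since openness then forces $t_0=0$. Constants are independent of $t$ unless written $O_t(1)$, and we drop the subscript on $A_t$. From $L_t(u)=2|P|$ we get
\begin{equation}\label{L1}
\int_Pu+\int_{\partial P}u\,d\sigma_t\leq C.
\end{equation}
Hence $u$ is locally bounded on $P$, and up to each open edge outside $F_0$.

Next, let $y$ be the distance to the line of an edge, and choose $x\geq1$ on $P$. The function $\psi=(xy)^{1/3}$ is concave with $\det D^2\psi\geq c$. The maximum $M$ of $w/\psi$ is attained in $P$, and there $-Aw\leq MH^{ij}\psi_{ij}\leq-cM\sqrt w$. Since $w=M\psi$ at that point, $M\leq C$. So
\begin{equation}\label{wbound}
w\leq C\dist(\cdot,\partial P)^{1/3}.
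\end{equation}
A subsequence of the $u_t$ converges locally uniformly in $P$, and its limit has $\det D^2u\geq c$ in the weak sense. By Alexandrov's theorem in the plane (see \cite{Fig}), the limit is strictly convex. Small sections are therefore uniformly compact, and Theorem \ref{thm:CLS} with Schauder estimates gives smooth convergence in $P$.

Let $p_0$ be an interior point of an edge $G\not\subset F_0$. Take coordinates centered at $p_0$ with $y=\ell_G$, and write $\eta=\log|z|^2$ with $z\in\C$. Guillemin's conditions say that $\phi$ and $\Phi=\log w-\eta$ are smooth in $(\xi,z)\in\R\times\C$, with $\phi$ a K\"ahler potential of volume density $e^\Phi$.

Choose $r$ with $u\leq C$ on $[-2r,2r]\times[0,2r]$. Then $\phi\geq2r(|\xi|+\eta_+)-C$. For a small fixed $r'$, the cylinder $\mathcal Z=\{|x|\leq r,\ |z|\leq r'\}$ lies in $\{y<r\}$, and $\xi$ and $\phi$ are bounded on it.

\begin{lemma}\label{lem:density}
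On $\mathcal Z\cap\{|x|\leq r/2\}$ we have $|\Phi|\leq C$.
\end{lemma}

\begin{proof}
For $p'\in\R^2$ put $\phi_{p'}=\phi-p'\cdot Du$. The boundary conditions give
\begin{equation}\label{expand}
\log w=\sum_e\log\ell_e+O_t(1),\qquad\phi_{p'}=-\sum_e\ell_e(p')\log\ell_e+O_t(1).
\end{equation}

We start with a real analogue of the Alexandrov--Bakelman--Pucci argument in \cite{CC}. If $\ell_e(p')>-1$ for all $e$, then $\log w-\phi_{p'}$ attains its maximum $M(p')$ in $P$, and $M$ is convex. At a maximum point $p$ we have $p'=p-D_{(\xi,\eta)}\log w$, and the Hessian of $\phi-\log w$ in $(\xi,\eta)$ is nonnegative. The Jacobian of $p\mapsto p'$ is then at most
$$\tfrac14\big(\Delta(\phi-\log w)\big)^2=(1+A/2)^2\leq C.$$
As $p'$ ranges over a fixed disk, the maximum points therefore cover an area at least $c$. One of them lies in a fixed compact subset of $P$, so $M\leq C$ somewhere in the disk. Apply this to three small disks surrounding $(0,-\gamma)$, with $\gamma\in(0,1)$ small. Convexity gives $M(0,-\gamma)\leq C$, and hence
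\begin{equation}\label{gamma}
w\leq Ce^{\gamma\eta}\quad\text{on }\mathcal Z.
\end{equation}

Now let $f(x)=\frac4\gamma\log(r^2-x^2)$ and $2k\geq\sup|A|$, and maximize
$$\Xi=\Phi+k\phi+e^{\gamma\eta/2}+f(x)$$
over $\mathcal Z$. The term $e^{\gamma\eta/2}=|z|^\gamma$ prevents a maximum on $z=0$, and $\Xi\leq C$ on $|z|=r'$. At an interior maximum, \eqref{ids} gives $\ip{\log w}{x}=-kx-f'H^{11}$. Since $H^{11}=wu_{yy}$, we find
$$0\geq\Delta\Xi=2k-A-kxf'+u_{yy}\Big(\tfrac{\gamma^2}4e^{\gamma\eta/2}-w\big((f')^2-f''\big)\Big).$$
As $xf'\leq0$, this and \eqref{gamma} give $(r^2-x^2)^2\leq Ce^{\gamma\eta/2}$. Then $e^f\leq Ce^\eta$, so $e^\Xi\leq Cw\leq C$. This bounds $\Phi$ from above.

For the lower bound, let $\psi=\sqrt{1+\xi^2}+\log(1+|z|^2)$ and $\Sigma=\sum_{e\neq G}|D\ell_e|(\log\ell_e)_-$. We have $\ell_e(p_0)\geq c|D\ell_e|\geq c$ for $e\neq G$. So \eqref{expand} and the similar expansion of $Du$ give
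$$\phi\geq c\Sigma-O_t(1),\qquad|\Phi|+\psi\leq C\Sigma+O_t(1).$$
For a large $k$ independent of $t$, the function $\Phi+k\phi-\psi$ thus attains its minimum on $\R\times\C$. At that point $\Delta\psi\leq C$. The arithmetic-geometric mean inequality then gives
$$e^\Phi\geq c(1+\xi^2)^{-3/2}(1+|z|^2)^{-2}.$$
Because $\phi\geq2r(|\xi|+\eta_+)-C$, the minimum is at least $-C$ when $k$ is large. Hence $\Phi\geq-C$ on $\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
We shrink $\mathcal Z$ freely and use $(x,z)$ as coordinates on it. The partial Legendre transform $U=y\eta-u$ is bounded, with $U_x=-\xi$ and $U_\eta=y$. The definition of $w$ and the Toda equation become
\begin{equation}\label{system}
U_{z\bar z}+e^\Phi U_{xx}=0,\qquad\Phi_{z\bar z}+(e^\Phi)_{xx}=-AU_{z\bar z}=-\partial_{\bar z}\Big(\frac1z\int_0^yA\,dy\Big).
\end{equation}
Put $W=-U_{xx}>0$. Since $\int W\,dx\leq C$, the first equation gives $\int(U(x,z)-U(x,0))\,dx\leq C|z|^2$. The integrand is nonnegative and uniformly Lipschitz in $x$, so it is at most $C|z|$. Convexity in $\eta$ gives $y\leq C|z|$.

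The right side of the second equation in \eqref{system} is thus the divergence of a bounded vector field. De Giorgi's theorem bounds $\Phi$ in $C^\alpha$. Schauder estimates, applied alternately to the two equations, then bound all derivatives of $U$ and $\Phi$.

On a fixed circle $|z|=r''$ we have $w\geq c$, so $y\geq c$ by \eqref{wbound}. Hence $W\geq c$ at some point inside. The Harnack inequality for $W_{z\bar z}+(e^\Phi W)_{xx}=0$ gives $W\geq c$ on a smaller cylinder. It follows that $y/|z|^2$ is bounded below, with bounded derivatives in $(x,|z|^2)$. So $u-y\log y$ is bounded in every $C^k$ near $p_0$, and $u_{xx}(x,0)=W\geq c$.

It remains to treat a vertex outside $F_0$. Take the two defining functions as coordinates $x,y$. On a small triangle $\{x+y\leq3r\}$ consider $u'=u+\theta(x+y)$. Here $\theta$ is a fixed convex function which vanishes on $[0,2r]$, with $\theta(s)-(3r-s)\log(3r-s)$ smooth on $[0,3r]$. Then $u'$ defines a metric on $\mathbb{CP}^2$, and by the estimates already proved its scalar curvature is bounded. Its entropy relative to the Fubini--Study metric is at most
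$$\int\Big(\log\det(D^2u')^{-1}+C(1+|Du'|)\Big),$$
which is bounded by \eqref{wbound}, \eqref{L1} and convexity.

Chen and Cheng \cite{CC} proved that metrics in a fixed K\"ahler class with bounded scalar curvature and entropy are uniformly equivalent, with potentials bounded in $C^{3,\alpha}$. Near our vertex the scalar curvature is a smooth function of the moment map, so all higher derivatives are bounded there too. This gives the convergence, and the limit is integrable by \eqref{L1}.
\end{proof}

\section{Growth of the Potential}\label{sec:growth}

From now on $u$ denotes the limit in Proposition \ref{prop:exist}, and $A$ is again the affine function of $(P,\sigma)$. Integrability alone gives only polynomial bounds for $u$. Uniform stability gives much more.

\begin{prop}\label{prop:upper}
Near each point of $F$ other than a crossing, $u\leq C\log(1/\dist(\cdot,F))$.
\end{prop}

\begin{proof}
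We prove the bound for $u=u_t$, uniformly for small $t$ in our sequence. Let $\lambda_e$ be the affine function vanishing on the edge $e$ with $\lambda_e(0)=1$. Put $\lambda=\min_e\lambda_e$ and $\lambda_F=\min_{e\subset F}\lambda_e$. For $q\in\partial P$ we have
$$\lambda(rq)=1-r,\qquad\lambda_F(rq)=1-r+r\lambda_F(q).$$
By \eqref{L1}, $u\leq C\lambda^{-2}$ and $|Du|\leq C\lambda^{-3}$. By strict convexity of the limit, $u\geq c$ where $\lambda\leq\frac12$.

For small $s>0$, put $\tau=\log(1/s)$ and
$$P_s=\{su<\lambda\},\quad m=|P\setminus P_s|,\quad\bar f=(u-\lambda/s)_+,\quad f=(u-\lambda_F/s)_+.$$
The function $f$ is convex and normalized. Set $\N=\int_Pf+\int_{\partial P}f\,d\sigma$. Uniform stability gives $L(f)\geq c\N$.

Let $\zeta(q)$ be the value of $u$ at the point where the segment $[0,q]$ leaves $P_s$. This point is $(1-s\zeta)q$, and $c\leq\zeta\leq Cs^{-2/3}$. Since $u$ increases along rays,
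\begin{equation}\label{zeta}
m\approx s\int_{\partial P}\zeta,\qquad\int_P\bar f\geq cs\int_{\partial P}\zeta^2,\qquad\text{so}\qquad c^2s^2\leq m^2\leq Cs\int_P\bar f.
\end{equation}

\emph{The competitor.} The projective map $\Theta(p,z)=(p,z)/(1-sz)$ takes the cone $\{0\leq sz<\lambda(p)\}$ onto $P\times[0,\infty)$. It takes the graph of $u$ over $P_s$ to the graph of a convex function $v$, which is smooth on $\oP$. Convexity of $u$ gives $0\leq v\leq u$.

The induced map $P_s\to P$ has Jacobian $J=(1+s\phi)(1-su)^{-3}\geq1$. At corresponding points $Dv=Du/(1+s\phi)$, and therefore
$$\det D^2v=\Big(\frac{1-su}{1+s\phi}\Big)^4\det D^2u\geq J^{-4}w^{-1}.$$
Now $L_t(u)=2|P|$, while $L_t(v)=\int H^{ij}v_{ij}\geq\int(2+\log(w\det D^2v))$. Hence
$$L_t(u-v)\leq\int_{P\setminus P_s}\log\frac1w+\int_{P_s}(J-1)\log w+4\int_{P_s}J\log J.$$
We have $\int_{P_s}(J-1)=m$ and $w\leq C$. Also $\log J\leq C\tau$, because $\lambda\geq cs$ on $P_s$. Since $J\log J\leq(J-1)(1+\log J)$, the last two terms are at most $Cm\tau$.

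For the first term, integration by parts gives $\int\prod_e\lambda_e^2\,\tr D^2u\leq C$. By H\"older's inequality $\int w^{-\epsilon}\leq C$ for a small $\epsilon>0$. Jensen's inequality then bounds the first term by $Cm\log(C/m)$. Thus
\begin{equation}\label{entropy}
L_t(u-v)\leq Cm\tau.
\end{equation}

We will show that $L(u-v)$ is essentially $L(f)$. Fix a small $\kappa>0$. Call a quantity \emph{negligible} if it is bounded by $C\kappa\N+C_\kappa s$ for small $s$, with $C$ independent of $\kappa$.

Let $G$ be a weighted edge meeting a null edge $E$. Use $x=\lambda_E\in[0,x_0]$ as a coordinate on $G$ near the common vertex, and write $g=u|_G$. Since $g'\leq C$, the set $\{g>x/s\}$ is an interval $[0,x_s)$, and
\begin{equation}\label{xs}
x_s^2/s\leq C\int_0^{x_0}f\,dx\leq C\N,\qquad\min(g,x/s)\leq x_s/s+C.
\end{equation}
Away from these intervals, $u$ is bounded and $f=0$ on the weighted edges. If
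$$Z=1+\sup_{\partial P\setminus F}\min(u,\lambda_F/s),$$
then \eqref{xs} shows that $C_\kappa sZ$ is negligible.

\emph{The interior integral.} The functions $\bar f$ and $f$ agree on segments $[0,q]$ with $q\in F$. On the other segments, $\bar f-f$ is at most $\min(u(q),\lambda_F(q)/s)$ and is supported in $1-r\leq su(q)$. So $\int(\bar f-f)\leq CsZ\int u\,d\sigma$ is negligible.

The region below the graph of $v$ is the image under $\Theta$ of $\{0\leq z<\min(u,\lambda/s)\}$, and $\Theta$ has Jacobian $(1-sz)^{-4}$. For $B=1$ or $B=A$ it follows that
$$\Big|\int_PB(u-v)-\int_PB\bar f\Big|\leq Cs\int_P\min(u,\lambda/s)^2\leq C_\kappa s+C\kappa s\int_{\partial P}\zeta^2.$$
In the last step we separated $\{\lambda>\kappa\}$, where $u\leq C_\kappa$, from its complement. By \eqref{zeta}, $\int B(u-v)-\int Bf$ is negligible.

\emph{The boundary integral.} With $G$ and $E$ as above, choose $p_\kappa\in P$ near the middle of $E$. We can arrange $\theta=1/\lambda_G(p_\kappa)\leq C$ and $\beta=1-\theta\lambda_E(p_\kappa)\geq1-\kappa$.

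Let $p\in G$ have coordinate $x\leq x_0$, and let $0\leq z<v(p)$. This inequality means $z<(1+sz)u(p/(1+sz))$. The point $p/(1+sz)$ is a convex combination of $p_\kappa$, with coefficient $\theta sz/(1+sz)$, and the point of $G$ with coordinate
$$x'=\frac{x+\beta sz}{1+(1-\theta)sz}.$$
Convexity of $u$ therefore gives
$$z':=\frac{(1-\theta su(p_\kappa))z}{1+(1-\theta)sz}\leq\min\Big(g(x'),\frac{x'}{\beta s}\Big).$$
In particular $v\leq CZ$ on $[0,x_0]$, so $\int v^2\,dx\leq CZ$. The projective map $(x,z)\mapsto(x',z')$ has Jacobian at least $1-C_\kappa s(1+z)$, and $x'\leq x_0+Cs$. Comparing areas,
\begin{align*}
\int_0^{x_0}v&\leq\int_0^{x_0}\min\Big(g,\frac x{\beta s}\Big)+C_\kappa sZ\\
&\leq\int_0^{x_0}\min\Big(g,\frac xs\Big)+C\kappa\frac{x_s^2}s+C_\kappa sZ.
\end{align*}
Using $v\leq u$ on the rest of $\partial P$, we see that $\int(u-v)\,d\sigma\geq\int f\,d\sigma$ up to a negligible error.

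\emph{Conclusion.} Since $L_1(u-v)\geq-C\int(u-v)$, taking $\kappa$ and $t$ small gives $L_t(u-v)\geq c\N-Cs$. By \eqref{zeta} and \eqref{entropy},
$$\N\leq C\tau\sqrt{s(\N+s)}+Cs.$$
Hence $\N\leq Cs\tau^2$, and so $m\leq Cs\tau$ and $x_s\leq Cs\tau$.

Let $q$ have small distance $d$ from a null edge $E$, and suppose $u(q)>\lambda_E(q)/s$. If $q$ lies on an adjacent weighted edge, then $d\leq Cx_s$. Suppose instead that $q$ stays a fixed distance from the other edges. The convex function $u-\lambda_E/s$ is positive on the intersection of $P$ with a half-plane through $q$, so $d\leq Cm$. In both cases $d\leq Cs\tau$, which fails for $s=cd/\log(1/d)$. Thus $u(q)\leq C\log(1/d)$ at these points. Convexity gives the same bound in a full neighborhood of a mixed vertex.
\end{proof}

\begin{prop}\label{prop:lower}
The function $u$ tends to $+\infty$ along $F$. On a weighted edge near a mixed vertex, $u\geq c\log(1/\dist(\cdot,F))$.
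\end{prop}

\begin{proof}
Let $p$ lie on a closed null edge $E\subset\{x=0\}$. Choose coordinates centered at $p$ such that $(0,2x_0]\times[0,y_0]\subset\oP\setminus F$ and $(0,y_0)$ is interior to $E$. At a mixed vertex, take the $x$-axis along the weighted edge.

Apply \eqref{parts} for $u_t$ to a smoothing of $\frac12(s-x)_+^2$ and let $t\to0$. This gives $\int_{\{x<s\}}H^{11}\leq Cs^3$. Summing over dyadic scales, with $\tau=\log(x_0/s)$ large,
$$\int_0^{y_0}\!\!\int_s^{x_0}x^{-3}H^{11}\,dx\,dy\leq C\tau.$$
On the other hand $H^{11}u_{xx}\geq1$, and convexity gives $\int_s^{x_0}xu_{xx}\,dx\leq C+2u(s/2,y)$. By the Cauchy--Schwarz inequality,
$$\tau^2\leq\big(C+2u(s/2,y)\big)\int_s^{x_0}x^{-3}H^{11}\,dx.$$
Renaming $s/2$ as $s$, we conclude that $\int_0^{y_0}(1+u(s,y))^{-1}dy\leq C/\tau$.

Proposition \ref{prop:upper} and convexity give $u(s,y)\leq u(s,0)+C\tau y$. Therefore
$$\log\Big(1+\frac{c\tau}{1+u(s,0)}\Big)\leq C,$$
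that is, $1+u(s,0)\geq c\tau$. The lower semicontinuous extension of a convex function is continuous along segments, so it equals $+\infty$ at $p$.
\end{proof}

\section{Proof of Main Result}\label{sec:mainproof}

By Theorem \ref{thm:CLS}, a curve can escape in finite length only if $h\to0$ along it. We will see that this forces it into a mixed vertex, so we begin by studying one such vertex.

Choose coordinates in which the vertex is the origin, the null edge $E$ lies in $\{x=0\}$, and the weighted edge $G$ has $\ell_G=y$. We keep the normalization $u\geq0$ and write $g(x)=u(x,0)$. Fix a small $b>0$ such that $A(0,y)$ is either positive on $(0,2b]$ or nonpositive on $[0,2b]$. Put
$$\hat u(\xi,y)=\inf_x\big(u(x,y)-\xi x\big).$$
This is convex in $y$. For $\xi_0$ very negative, $(\xi,y)$ are coordinates on the region $\mathcal R=\{\xi\leq\xi_0,\ 0\leq y\leq b\}$. There $\hat u_\xi=-x$, $\hat u_{\xi\xi}=-V$ and $\hat u_y=\eta$. The functions $V$ and $w/y$ are smooth up to $y=0$, where both equal $1/g''$. Propositions \ref{prop:upper} and \ref{prop:lower} give
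\begin{equation}\label{logs}
\hat u(\xi,0)\geq c\log|\xi|,\qquad0\leq\hat u(\xi,y)\leq C\log|\xi|\quad(0\leq y\leq2b).
\end{equation}
In particular $|\xi|x\leq C\log|\xi|$ on $\mathcal R$.

For a point $q$ with coordinates $(\xi,y)$, set
$$h_G(q)=\inf_G(u-T_q)=\hat u(\xi,0)-\hat u(\xi,y)+y\eta.$$
The infimum is attained at the \emph{foot} $x'$ of $q$, defined by $g'(x')=\xi$. By convexity, $h_G$ is nondecreasing in $y$ for fixed $\xi$. By \eqref{logs}, $h_G+|\eta|\leq C\log|\xi|$ on $y=b$.

Let $q=(x,y)\in\mathcal R\cap P$ and $N=\min(1,h(q))$. Since $S_N(q)$ is balanced and lies in the positive quadrant,
\begin{equation}\label{box}
S_N(q)\subset(0,Cx)\times(0,Cy).
\end{equation}
Take $b$ small and $\xi_0$ very negative. The closure of this section can then meet $\partial P$ only in $G$, as $u=\infty$ on $E$. Hence $\min(1,h)=\min(1,h_G)$ on $\mathcal R$.

At points of $\mathcal R$ where $h_G\leq1$, we claim that
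\begin{equation}\label{invariant}
|y\,\partial_y\log w|\leq C,\qquad|y\,\partial_\xi\log h_G|\leq C\sqrt w,\qquad y^2V+y^3|V_y|\leq Ch_Gw,
\end{equation}
with derivatives taken in the coordinates $(\xi,y)$. These inequalities are invariant under rescaling $u$, adding affine functions to it, and affine changes of coordinates which preserve the line $y=0$. We may therefore normalize the section of height $h_G$ as in Theorem \ref{thm:CLS}. Then $h_G=1$ and $y\approx1$, since the section touches $G$. All the quantities are bounded by that theorem, including $\partial_\xi h_G=x-x'-y\,\partial_yx$.

The first lemma shows that sections cannot be low at a definite distance from $G$. It is a Bonnet--Myers argument on the line $y=b$.

\begin{lemma}\label{lem:myers}
For all $\xi\leq\xi_0$ we have $h_G(\xi,b)\geq c$. Consequently $w\leq Cx^2$ on $y=b$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon<h_G(\xi_0,b)$, and let $I$ be a component of $\{\xi<\xi_0:h_G(\xi,b)<\epsilon\}$. By monotonicity, \eqref{invariant} holds on all of $I\times(0,b]$. Define
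$$R(\xi,y)=\hat u(\xi,y)-\hat u(\xi,b)-(y-b)\hat u_y(\xi,b).$$
On $I\times[0,b]$ we have $0\leq R\leq\epsilon$. By \eqref{invariant},
$$V+R_{\xi\xi}=V(\xi,b)+(y-b)V_y(\xi,b)\leq C\epsilon\,w(\xi,b).$$
With $a=\sup|A|$, put
$$\Lambda(\xi)=\int_0^b(b-y)(\log w+aR)\,dy+bR(\xi,0).$$
We integrate \eqref{toda} against $b-y$, using $w=0$ and $w_y=V$ on $y=0$. For $\epsilon$ small this gives
\begin{align*}
\Lambda''&\leq-w(\xi,b)+b(V+R_{\xi\xi})(\xi,0)+a\int_0^b(b-y)(V+R_{\xi\xi})\,dy\\
&\leq-\tfrac12w(\xi,b).
\end{align*}
The first inequality in \eqref{invariant} shows that $\Lambda=\frac{b^2}2\log w(\xi,b)+O(1)$. So $\rho=e^{\Lambda/b^2}$ is comparable to $\sqrt{w(\xi,b)}$. In the variable $\varsigma$ defined by $d\varsigma=\rho\,d\xi$, it satisfies
$$\frac{d^2\rho}{d\varsigma^2}=\frac{\Lambda''}{b^2\rho}\leq-c\rho.$$
Since $\rho>0$, Sturm comparison bounds the $\varsigma$-length of $I$. Thus $\int_I\sqrt{w(\xi,b)}\,d\xi\leq C$.

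At the right endpoint of $I$ we have $h_G=\epsilon$, so the second inequality in \eqref{invariant} gives $h_G\geq c\epsilon$ on $I$. The last assertion follows from \eqref{box} and $\sqrt w\approx|S_N|/N$.
\end{proof}

\begin{lemma}\label{lem:absorb}
If $A(0,y)>0$ for $y\in(0,2b]$, then $h_G(\xi,b)\leq C$ for all $\xi\leq\xi_0$.
\end{lemma}

\begin{proof}
It is enough to consider $\xi\to-\infty$. Let $q$ have coordinates $(\xi,b)$, and write $h=h_G(q)$. Set
$$T=T_q+\frac h2\Big(1-\frac y{2b}\Big),\qquad S=\{u<T\}.$$
The closure of $S$ misses $G$, and $y\leq2b$ on $S$. Moreover $0\leq T\leq C\log|\xi|-|\xi|x$ on $S$, so $x\to0$ there. Hence $S\Subset P$.

The Hessian of $(T-u)_+$ is $-D^2u$ on $S$, plus a nonnegative measure on $\partial S$. So \eqref{parts} gives $\int_SA(T-u)\leq2|S|$. On $S$ we have $T-u\leq h/2$ and $A\geq-o(1)$. On $\frac12(q+S)$ we have $T-u\geq h/8$ and $y\geq b/2$, so $A\geq c$. Therefore $(c-o(1))h\leq2$.
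\end{proof}

We can now bound the metric on $G$ from below at infinitely many scales.

\begin{lemma}\label{lem:scales}
There are arbitrarily small $x_*>0$ such that $g''\geq c/x_*^2$ on $(0,x_*]$, with $c$ independent of $x_*$.
\end{lemma}

\begin{proof}
Write $x(\xi,y)$ for the coordinate $x$ on $\mathcal R$, and consider the decreasing function
$$X(\mu)=x(-\mu,0)+x(-\mu,b)+1/\mu.$$
By \eqref{logs}, $\int^MX\,d\mu\leq C\log M$, while $\int^Mx(-2\mu,0)\,d\mu\geq c\log M$ for large $M$. So there are arbitrarily large $\mu$ with $x_*:=x(-2\mu,0)\geq cX(\mu)$. Fix one, and let $\rho=1/X(\mu)\leq\mu$. For any $\xi_1\leq-2\mu$, consider
$$Q=\{|\xi-\xi_1|<\rho,\ 0<y\leq b\}.$$
On $Q$ we have $\xi\leq-\mu$. Lemma \ref{lem:myers} thus gives $w\leq C\rho^{-2}$ on the top side of $Q$.

Put $2k=\sup_QA_+$. We have $\phi=h_G-\hat u(\xi,0)$, so the oscillation of $\phi$ on $Q$ is at most $2+\sup h_G(\xi,b)$. We claim that $k\operatorname{osc}_Q\phi\leq C$. If $A(0,\cdot)$ is positive on $(0,2b]$, this is Lemma \ref{lem:absorb}. Otherwise $A\leq Cx$, so $k\leq C|\xi_1|^{-1}\log|\xi_1|$, while $h_G\leq C\log|\xi_1|$.

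Let $f(\xi)=2\log(\rho^2-(\xi-\xi_1)^2)$ and $\psi(y)=y(2b-y)+\epsilon$, with $\epsilon>0$. The function
$$\Xi=\log w+k\phi+f(\xi)-\log\psi(y)$$
tends to $-\infty$ on the bottom and the lateral sides of $Q$. At an interior maximum, \eqref{ids} gives $\ip{\log w}{y}=-ky+H^{22}\psi'/\psi$. Hence
$$0\geq\Delta\Xi=2k-A+\frac{ky\psi'}\psi+f''u_{xx}+\frac{2H^{22}}\psi.$$
Since $\psi'\geq0$ and $H^{22}=wu_{xx}$, we get $2we^f/\psi\leq|f''|e^f\leq C\rho^2$ at that point. The same bound holds on the top side.

Evaluate $\Xi$ on $\xi=\xi_1$, where $e^f=\rho^4$, and let $\epsilon\to0$. We find $w/y\leq C\rho^{-2}\leq Cx_*^2$. Letting $y\to0$ gives $1/g''\leq Cx_*^2$ at every point with $g'\leq-2\mu$, that is, on $(0,x_*]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:exist} and \ref{prop:lower} give an integrable solution tending to $+\infty$ along $F$. Suppose its metric is incomplete. Then there is a curve of finite length which eventually leaves every compact subset of $\oP\setminus F$. We may perturb it to lie in $P$. By Theorem \ref{thm:CLS}, the length remaining after a point $q$ is at least $c\sqrt{\min(1,h(q))}$. So $h\to0$ along the curve.

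Let $p'\in\partial P\setminus F$ attain $h(q)$. On the segment $[p',q]$, the function $u$ is within $h(q)$ of an affine function. Since $u$ is strictly convex on $\oP\setminus F$ and $q$ approaches $F$, the point $p'$ approaches $F$ too. So it lies on a weighted edge $G$ close to a mixed vertex. In the coordinates of that vertex, $\xi(q)\to-\infty$ and $h_G(q)\to0$. Lemma \ref{lem:myers} and the monotonicity of $h_G$ force $y(q)<b$.

The regions $\mathcal R$ of different mixed vertices are a positive distance apart. The curve therefore ends in a single one, and its foot $x'$ tends to $0$.

Take $x_*$ as in Lemma \ref{lem:scales}, and a point $q_0$ of the curve with foot $x_*$. Divide the rest of the curve at points $q_j$, so that the arc from $q_j$ to $q_{j+1}$ has length $c_0\sqrt{h_j}$. Here $h_j=h(q_j)$ and $c_0$ is small. These arcs exhaust the curve, since $h$ is bounded below on each compact part of it.

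Let $d_j$ be the length of the longest horizontal chord of $S_{h_j}(q_j)$. By Theorem \ref{thm:CLS},
$$|\xi-\xi(q_j)|\leq Cc_0h_j/d_j$$
along the $j$-th arc. Consider the interval $I_j=\{x:g(x)-T_{q_j}(x,0)\leq2h_j\}$. By convexity it lies in the dilate of $\overline{S_{h_j}(q_j)}$ by $2$ about $q_j$, so its length is at most $2d_j$. The minimum of $g-T_{q_j}$ is $h_j$, so $|g'-\xi(q_j)|\geq h_j/(2d_j)$ outside $I_j$. For $c_0$ small, the feet of $q_j$ and $q_{j+1}$ therefore both lie in $I_j$.

By Lemma \ref{lem:scales}, $I_j\cap(0,x_*]$ has length at most $Cx_*\sqrt{h_j}$. This bounds the change in $\min(x',x_*)$ from $q_j$ to $q_{j+1}$. Summing over $j$,
$$x_*\leq Cx_*\sum_j\sqrt{h_j}.$$
So the length of the curve after $q_0$ is at least $c$. This length tends to $0$ with $x_*$, a contradiction. The metric is complete.

We turn to uniqueness. Let $u$ now be any normalized integrable solution tending to $+\infty$ along $F$. Choose a smooth convex $\beta\geq0$ on $[0,\infty)$ with compact support, $\beta'(0)=-1$, and $\beta''>0$ on $[0,2]$. By \eqref{parts} and $L(1)=0$,
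$$\frac1N\int_P\beta''(u/N)|\nabla u|^2+2\int_P\beta'(u/N)=L\big(N\beta(u/N)-N\beta(0)\big).$$
As $N\to\infty$, the right side tends to $-L(u)$. Hence $L(u)\leq2|P|$ and $\int_{\{u<2N\}}|\nabla u|^2\leq CN$.

Let $\chi_N=\chi(u/N)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $f$ smooth on $\oP$, \eqref{parts} gives
$$\Big|\int_P\chi_N^2H^{ij}f_{ij}-L(\chi_N^2f)\Big|\leq\frac CN+\frac C{\sqrt N}\Big(\int_P\chi_N^2\tr H\Big)^{1/2}.$$
Taking $f=|p|^2$ shows that $\tr H$ is integrable. Then \eqref{parts} follows for every smooth $f$.

If $u'$ is a second such solution, apply this to $f(p)=u'(rp)$ and let $r\uparrow1$. We obtain $\int H^{ij}u'_{ij}\leq L(u')\leq2|P|$, and the same with $u$ and $u'$ exchanged. But $H^{ij}u'_{ij}+H'^{ij}u_{ij}\geq4$ pointwise, with equality only where $D^2u=D^2u'$. So $u=u'$.

Finally, suppose $P$ is the moment polygon of $X$. The map $Du:P\to\R^2$ is onto. The Legendre transform and Guillemin's conditions therefore produce an invariant K\"ahler metric on $X\setminus D$ with moment image $\oP\setminus F$. It is extremal because $A$ is affine, and its volume is a constant multiple of $|P|$. It is complete because its quotient by the compact torus is the Hessian metric.
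\end{proof}

\section{Uniformly Stable Polygons}\label{sec:stable}

We first compare our hypothesis with Donaldson's. For a null edge $E\subset\{x=0\}$, define a measure on $E$ by
$$L_E(m)=\lim_{s\to0}s^{-1}L(m\,\mathbf 1_{\{x<s\}}).$$
In unimodular coordinates it is $-A\,dy$, plus a positive point mass at each mixed endpoint. For $\psi$ affine on $E$,
$$L\big((s\psi-x)_+\big)=\tfrac12s^2L_E(\psi_+^2)+O(s^3).$$

\begin{prop}\label{prop:criterion}
The pair $(P,\sigma)$ is uniformly stable if and only if the following hold.
\begin{enumerate}
\item[(i)] $L(f)>0$ for every integrable convex function $f$ which is not affine.
\item[(ii)] $A<0$ at every crossing.
\item[(iii)] $L_E(\psi_+^2)>0$ for every null edge $E$ and every affine $\psi$ with $\psi_+\not\equiv0$ on $E$.
\end{enumerate}
\end{prop}

Condition (i) already implies (ii) and (iii) with weak inequalities. For constant $\psi$, condition (iii) is Sz\'ekelyhidi's numerical constraint; see \cite{AAS}.

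\begin{proof}
For necessity, test with dilates of $f$, with small creases cutting off a crossing, and with $(s\psi-x)_+$.

For sufficiency, we first show that $L_E(\varphi^2)>0$ for every convex $\varphi\geq0$ in $L^2(E)$ which is not identically zero. This is clear from (ii) if $A\leq0$ on $E$. Otherwise, let $\psi$ be the affine function agreeing with $\varphi$ at the ends of the interval $E\cap\{A>0\}$. Then $\psi\geq\varphi$ on this interval and $\psi_+\leq\varphi$ off it, so $L_E(\varphi^2)\geq L_E(\psi_+^2)$. If $\psi_+\equiv0$, then $\varphi$ is supported where $A\leq0$, and positivity is again clear.

Suppose that normalized convex functions $f_k$ have $\int_Pf_k=1$ and $\limsup L(f_k)\leq0$. Then $\int f_k\,d\sigma$ is bounded, and a subsequence converges in $P$ to an integrable convex $f$. If $N_k\to\infty$ slowly enough, then $\min(f_k,N_k)\to f$ in $L^1(P)$, and $\liminf L(\min(f_k,N_k))\geq L(f)$.

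The convex functions $\tilde f_k=(f_k-N_k)_+$ eventually vanish on each compact subset of the union of $P$ and the open weighted edges. As they increase along rays and are bounded in $L^1(\sigma)$, the weak limit $\nu$ of $\tilde f_k\,dp$ is carried by $F$.

Near a null edge, integrate $\tilde f_k$ along short parallel segments transverse to it. At a mixed vertex, take these parallel to the weighted edge, and include the segment lying on that edge. The square root of the integral is a convex function of the segment, by the reversed Brunn--Minkowski inequality for complements of convex sets in a quadrant \cite{KT}.

It follows that $\nu$ consists of point masses at the crossings and densities $\varphi_E^2\,dy$ with $\varphi_E\geq0$ convex. It also follows that $\liminf\int\tilde f_k\,d\sigma$ is at least the total contribution of the point masses in $\sum_EL_E(\varphi_E^2)$. Hence
$$0\geq L(f)+\sum_EL_E(\varphi_E^2)+\sum_{\text{crossings }p}|A(p)|\,\nu(\{p\}).$$
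This forces $f=0$ and $\nu=0$, contradicting $\int_Pf+\nu(F)=1$.
\end{proof}

\begin{lemma}\label{lem:open}
Let $(P,\sigma)$ be uniformly stable. Then so is $(P',\sigma')$ in either of the following cases.
\begin{enumerate}
\item[(a)] $P'$ is obtained by small translations of the edges, keeping their densities.
\item[(b)] $P'$ is obtained by cutting off a small neighborhood of a crossing with new null edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Primes refer to $P'$, and $o(1)$ refers to $P'\to P$. In both cases $A'\to A$.

(a) Write $P=(1-\epsilon)P'+\epsilon P''$, where $\epsilon=o(1)$ and $P''$ is close to $P$ with the same normals. Given a normalized convex $f'$ on $P'$, let $f$ be the normalized convex function on $P$ whose sublevel sets are $S=(1-\epsilon)S'+\epsilon P''$, where $S'$ runs over those of $f'$. On each edge, $\sigma(e\setminus S)\leq(1+o(1))\sigma'(e'\setminus S')$.

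If $d_e$ is the distance from $S'$ to the line of $e'$, then $d_e\leq C|P'\setminus S'|$. The formula for mixed areas gives
$$|P\setminus S|=(1-\epsilon)^2|P'\setminus S'|+\epsilon(1-\epsilon)\sum_e|e''|d_e=(1+o(1))|P'\setminus S'|.$$
For $p'\in P'\setminus S'$, let $a(p')$ be a vertex of $P''$ which is extreme in the direction of $p'$ from its nearest point in $S'$. The map $p'\mapsto(1-\epsilon)p'+\epsilon a(p')$ is injective into $P\setminus S$, because it preserves that direction, and it is piecewise a homothety. Thus
$$\int_{P\setminus S}A=\int_{P'\setminus S'}A'+o(1)|P'\setminus S'|.$$
Integrating over the level, and using $\int f'\,d\sigma'\leq L'(f')+C\int f'$, we get $(1+o(1))L'(f')\geq(\delta-o(1))\int f'$.

(b) Fix a triangle $\mathcal U$ at the crossing, not containing $0$, on which $A\leq-\delta/2$. Suppose $P\setminus P'$ lies within $\epsilon$ of the crossing. Given a normalized Lipschitz convex $f$ on $P'$, let $\tilde f$ be the supremum on $P$ of $0$ and the supporting affine functions of $f$ at points of $P'\setminus\mathcal U$.

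If $q\in P\setminus P'$ and $\tilde f(q)>2z>0$, then one of these affine functions exceeds $z$ on a segment of length $c$ starting at $q$. Hence $|\{\tilde f>z\}|\geq c\dist(q,\partial P)$. This gives $|\{\tilde f>2z\}\setminus P'|\leq C\epsilon|\{\tilde f>z\}|$, and so $\int_{P\setminus P'}\tilde f\leq C\epsilon\int_P\tilde f$. Since $\tilde f\leq f$, with equality outside $\mathcal U$,
$$L'(f)\geq L(\tilde f)-C\epsilon\int_P\tilde f+\frac\delta2\int_{P'}(f-\tilde f)-o(1)\int_{P'}f\geq\frac\delta4\int_{P'}f.$$
Lipschitz functions suffice, by dilation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Openness in (a) is Lemma \ref{lem:open}(a). For an invariant PT metric, $H$ is comparable to $\operatorname{diag}(x^2,1)$, $\operatorname{diag}(x^2,y)$ or $\operatorname{diag}(x^2,y^2)$ near the points of $F$. Cutting off at a small distance from $F$ then extends \eqref{parts} to all smooth $f$. So an extremal PT metric solves \eqref{abreu}, and for convex $f$
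$$L(f)\geq c\int_P\dist(\cdot,\partial P)^2\tr D^2f.$$
For normalized $f$, the right side bounds $f$ on compact subsets of $P$. Integrating twice along rays shows that it bounds $\int_Pf$ as well. This is uniform stability.

For (b), start from the unit square with null edges $x=0$ and $y=0$. The solution $H=\operatorname{diag}(x^2(1-x),y^2(1-y))$ shows in the same way that it is uniformly stable. Blow up a node of $D$, add the exceptional curve to $D$, and repeat. This leaves $X\setminus D=\C^2$ unchanged, and by Lemma \ref{lem:open}(b) small blow-ups preserve uniform stability. Theorem \ref{thm:main} gives the metric.

Once the chain has three curves, one of them meets the others in two points. An extremal PT metric on $X\setminus D$ would induce one on this twice-punctured sphere \cite{Auv}. There is no such metric. Constant curvature is excluded by Gauss--Bonnet, and otherwise the metric is rotationally symmetric with $H$ a nonzero cubic having two double roots.
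\end{proof}

Two questions remain in dimension two. The first concerns polygons which satisfy (i) of Proposition \ref{prop:criterion} but have equality in (ii) or (iii). Our comparison at a mixed vertex depends on the logarithmic upper bound, which is not available there. The second is to identify the asymptotics of the metric and decide when it is gnarled. Corollary \ref{cor:main}(b) suggests that collapsing of components of $D$ must also be allowed.

\end{document}
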